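\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\wC}{\widehat{\mathbb{C}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\area}{area}

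\title{Sierpinski Carpet Hyperbolic Components are Bounded}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove McMullen's conjecture that every hyperbolic component of rational maps with Sierpinski carpet Julia sets is bounded in moduli space. More generally, a hyperbolic component is bounded whenever its Julia sets cannot be disconnected by removing a countable set. Every map in the closure of such a component has polynomial-like restrictions of definite modulus that capture all critical orbits. These results follow from \emph{a priori} bounds depending only on the degree and on the number of postcritical Fatou components.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\M_d=\Rat_d/\PSL_2(\C)$ be the moduli space of rational maps of degree $d\ge 2$. The maps all of whose critical orbits tend to attracting cycles are called \emph{hyperbolic}. Their classes form an open subset of $\M_d$, whose connected components are the \emph{hyperbolic components}. Such a component is \emph{bounded} if its closure is compact. Marking the fixed points replaces $\M_d$ by a finite branched cover and has no effect on boundedness.

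The Julia sets $J_f$ of the maps in a hyperbolic component are all homeomorphic, and one would like to read boundedness from their topology. The basic problem goes back to McMullen \cite{McM95}.

\begin{conj}\label{conj:main}
A hyperbolic component whose Julia sets are Sierpinski carpets is bounded in $\M_d$.
\end{conj}

Dudko and Luo \cite{DL25} proved this for components of \emph{disjoint type}, that is, for maps with $2d-2$ distinct attracting cycles. We prove the conjecture in full, and under a weaker topological hypothesis. Say that $J_f$ has \emph{no countable cut set} if $J_f\setminus Y$ is connected for every countable set $Y$, finite and empty sets included. Carpet Julia sets have this property. So do many Julia sets with touching Fatou components; see Remark~\ref{rmk:example}.

\begin{maintheorem}[Parameter Space]\label{thm:A}
Let $\HH\subset\M_d$ be a hyperbolic component whose Julia sets have no countable cut set. Then $\HH$ is bounded. In particular, Conjecture~\ref{conj:main} holds in every degree and for every type of component.
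\end{maintheorem}

The proof also controls the dynamics on the closure of $\HH$. The next statement extends the quadratic-like bounds of \cite[Theorem B]{DL25}.

\begin{maintheorem}[Dynamical Plane]\label{thm:B}
For $\HH$ as in Theorem~\ref{thm:A} there is $\varepsilon>0$ with the following property. Every $[f]\in\overline{\HH}$ has finitely many polynomial-like restrictions
\[
f^{p_i}\colon U_i\longrightarrow V_i,\qquad \Mod(V_i\setminus\overline{U_i})\ge\varepsilon,
\]
with connected Julia sets and pairwise disjoint ranges $V_i$. The union of their filled Julia sets meets every critical orbit of $f$ and contains every non-repelling periodic point.

In the carpet case, the restrictions correspond to the periodic Fatou components of a map in $\HH$, with the same periods and degrees.
\end{maintheorem}

Both theorems are deduced from the \emph{a priori} bounds of Theorem~\ref{thm:C} below. Theorem~\ref{thm:A} is a sufficient condition only. Components with countable cut sets, such as the unbounded component of $z^2$, are not treated here. We also make no claim about the homeomorphism type of $\overline{\HH}$, which is determined in \cite{DL25} for carpets of disjoint type.

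\subsection{Historical background}
Conjecture~\ref{conj:main} is modeled on Thurston's theorem that an acylindrical hyperbolic $3$-manifold has a compact deformation space \cite{Thu86}. Criteria for a hyperbolic component to be unbounded were found by Makienko \cite{Mak00} and Tan Lei \cite{Tan02}. In the other direction, Epstein \cite{Eps00} proved that quadratic components with two attracting cycles of periods at least two are bounded. Nie and Pilgrim obtained related results for bicritical maps and for quartic Newton maps \cite{NP22,NP20}. For carpet components of any type, Luo \cite{Luo21} proved that quasi post-critically finite degenerations stay bounded.

The proof of Dudko and Luo takes place on the boundary of $\HH$, among maps with Siegel disks. It rests on pseudo-Siegel bounds, which require one critical point for each cycle. We work inside $\HH$ and need no neutral renormalization theory.

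Several of our tools come from earlier work. The near-degenerate point of view and the disks of \S\ref{ss:disks} are due to Kahn \cite{Kah06}. The pull-off argument of \S\ref{sec:pull} follows \cite{DL25}, where it builds on Pilgrim's description of carpets by the absence of periodic arcs \cite{Pil94}. We also take from \cite{DL25} the division into arc and loop degeneration, and the names \emph{localization} and \emph{calibration} for two steps that play similar roles there. The estimate of \S\ref{sec:loop} adapts an argument of Douady and Hubbard \cite{DH93}. Stable sets are taken from Cui, Gao and Zeng \cite{CGZ24}. The construction in \S\ref{sec:cut} parallels their Fatou chains and the clusters of Dudko, Hlushchanka and Schleicher \cite{DHS22}.

\begin{rmk}
In lectures in 2022, Kahn presented an approach to Conjecture~\ref{conj:main} for components of all types; see \cite[Remark 1.2]{DL25} and \cite[\S2]{Dud25}. According to \cite{DL25}, it estimates the degeneration around small Julia sets, as the present paper does. We know of no written account of that approach, and cannot say how far the two arguments overlap.
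\end{rmk}

\subsection{\emph{A priori} bounds}
Let $f$ be hyperbolic, and let $P_f$ be the closure of the union of the forward orbits of its critical values. A Fatou component is \emph{postcritical} if it meets $P_f$. There are finitely many such components. We write $q(f)$ for their number and $O_f$ for the union of their closures. A continuum in $\wC$ is \emph{full} if its complement is non-empty and connected.

\begin{defn}\label{defn:adm}
A compact set $K\subset\wC$ is \emph{stable} if $f(K)\subset K$, and every connected set $C$ with $C\cap K\neq\emptyset$ and $f(C)\subset K$ is contained in $K$. Intersections of stable sets are stable, so there is a smallest stable set $K_f$ containing $O_f$.

The hyperbolic map $f$ is \emph{admissible} if all components of $f^{-n}(K_f)$ are full, for all $n\ge0$. Its \emph{core surface} is $X_f:=\wC\setminus K_f$.
\end{defn}

A carpet map is admissible, with $K_f=O_f$. In general, $f$ is admissible if and only if $J_f$ has no countable cut set (Theorem~\ref{thm:cut}).

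The core surface is a hyperbolic surface whose ends are funnels. We measure its \emph{arc degeneration} by the total length $L_f$ of the boundary of its convex core, and its \emph{loop degeneration} by the reciprocal of the length of its shortest closed geodesic.

\begin{maintheorem}[\emph{A priori} bounds]\label{thm:C}
For all $d$ and $q$ there is a constant $M$ such that every admissible map $f$ of degree $d$ with $q(f)\le q$ satisfies:
\begin{enumerate}
\item $L_f\le M$;
\item every closed geodesic of $X_f$ has length at least $1/M$.
\end{enumerate}
\end{maintheorem}

\subsection{Outline of the proof of Theorem~\ref{thm:C}}
The two bounds are proved in turn, and the first is the main one.

\subsection*{Step 1: arc degeneration}
Each component $A$ of $K_f$ lies in a conformal disk $V_0(A)$, obtained by gluing $A$ to an annular cover of $X_f$. Suppose that $L=L_f$ is large. We estimate the hyperbolic diameter of $A$ in this disk in two incompatible ways.

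The surface $X_f$ is swept out by arcs, of total transverse measure $L/2$. For a fixed $N$, all but a bounded measure of them are cut by components of $f^{-N}(K_f)\setminus K_f$. There are boundedly many such components, so one of them is long. It follows that some $A$ has diameter at least a definite multiple of $L$.

On the other hand, most cuts occur within bounded distance of the convex core. Hence pulling back by $f^N$ increases every distance of order $L$ by a definite multiple of $L$. For a suitable radius $t$, much smaller than $L$, the balls of radius $t$ around the attracting points then pull back into themselves. An immediate basin cannot leave such a ball, and so every $A$ has diameter $o(L)$.

\subsection*{Step 2: loop degeneration}
Once $L$ is bounded, the components of $f^{-1}(K_f)$ remove only a bounded modulus from the collar of a short geodesic. This gives a linear inequality involving a Thurston matrix. The matrix has spectral radius less than one and belongs to a finite list, so the collars have bounded moduli.

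\subsection*{Structure of the paper}
Section~\ref{sec:core} sets up the geometry of core surfaces. Step 1 occupies \S\S\ref{sec:pull}--\ref{sec:arc}, and Step 2 is \S\ref{sec:loop}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in \S\ref{sec:compact}. Section~\ref{sec:cut} characterizes admissible maps; it is not needed for Conjecture~\ref{conj:main}.

\subsection*{Notations}
In \S\S\ref{sec:core}--\ref{sec:compact} we fix $d$ and $q$. A constant is \emph{universal} if it depends only on them, and $O(1)$ denotes a quantity bounded by a universal constant. Hyperbolic metrics have curvature $-1$. A cylinder of circumference $1$ and height $H$ has modulus $H$. The extremal width of a curve family is the reciprocal of its extremal length.

\section{Core surfaces of admissible maps}\label{sec:core}

In this section we attach two structures to an admissible map: a disk around each component of $f^{-n}(K_f)$, and a foliation of $X_f$ by arcs.

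\subsection{Hyperbolic maps and stable sets}
We use three standard facts about a hyperbolic map $f$; see \cite[\S19]{Mil06} and \cite[Chapters 3 and 4]{McM94}.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} There is $\theta<1$ such that, for each closed round disk $D$ disjoint from $P_f$, the components of $f^{-n}(D)$ have spherical diameter at most $C(f,D)\,\theta^n$.
\item\label{H2} The Julia set has zero area. If it is connected, then the Riemann map of each Fatou component extends continuously to the closed disk.
\item\label{H3} Over a hyperbolic component, the Julia set locally moves holomorphically, compatibly with the dynamics, and never meets a critical point. In particular, $q(f)$ and the homeomorphism type of $J_f$ are constant.
\end{enumerate}
Note that $P_f\subset\Int O_f$, and that every Fatou component eventually maps into $O_f$.

It follows from the definition that the preimage of a stable set $K$ is stable. Therefore each component of $K$ is a component of $f^{-n}(K)$ for every $n$. The union of the components of $K_f$ that meet $O_f$ is stable, so it is all of $K_f$. Thus every component of $K_f$ contains a postcritical Fatou component.

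If $J_f$ is a carpet, then the closures of the Fatou components are pairwise disjoint closed Jordan disks, and $f^{-n}(O_f)$ is a finite union of them. Hence $K_f=O_f$ and $f$ is admissible.

\subsection{Funnels}
From now until the end of \S\ref{sec:compact}, $f$ is admissible of degree $d$, with $q(f)\le q$. Put
\[
K=K_f,\qquad K_n=f^{-n}(K),\qquad X_n=\wC\setminus K_n,\qquad X=X_0,\qquad L=L_f .
\]
Let $m\le q$ be the number of components of $K$. Then $K_n$ has at most $d^nm$ components. They are full and have interior, so $X_n$ is connected. The maps $f^k\colon X_{n+k}\to X_n$ are unbranched coverings.

We have $K_1\ne K$, since otherwise $K$ would contain the Fatou set, which is dense. So $K_1$ has $m_1>m$ components. Comparing Euler characteristics gives $m_1-m=(d-1)(m-2)$, and hence $m\ge3$.

Each component $A$ of $K_n$ is surrounded by a simple closed geodesic $\gamma_n(A)$ of $X_n$, of length $\ell_n(A)$. It bounds a Jordan disk $D_n(A)\supset A$. For fixed $n$ these disks have disjoint closures. The \emph{funnel} $F_n(A)=D_n(A)\setminus A$ satisfies
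\begin{equation}\label{eq:funnel}
\Mod F_n(A)=\frac{\pi}{2\ell_n(A)} .
\end{equation}
Let $\Gamma_n$ be the union of the curves $\gamma_n(A)$, and put $\Gamma=\Gamma_0$. Then $\Gamma_n=f^{-n}(\Gamma)$ has length $d^nL$ in $X_n$. By the Schwarz lemma, its length in $X$ is at most $d^nL$.

\subsection{The disks $V_n(A)$}\label{ss:disks}
Let $A$ be a component of $K_n$. The annular cover of $X_n$ associated with $\gamma_n(A)$ contains a copy of $F_n(A)$ as one of its halves. Glue $D_n(A)$ to the cover along this copy. The result is a conformal disk $V_n(A)\supset D_n(A)$, with a holomorphic map
\[
\pr\colon V_n(A)\longrightarrow X_n\cup A
\]
that is the identity on $D_n(A)$ and the covering map off $A$. We write $\dist_n$ and $\diam_n$ for hyperbolic distances and diameters in $V_n(A)$.

The map $f^n$ lifts to the annular covers. This gives a proper holomorphic map $f^n\colon V_n(A)\to V_0(f^n(A))$ of degree at most $d^n$, under which the preimage of $f^n(A)$ is $A$.

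If $A$ is a component of $K$, then the inclusion $X_n\subset X$ also lifts to the annular covers. This gives a holomorphic map
\[
\iota\colon V_n(A)\longrightarrow V_0(A)
\]
that is the identity near $A$ and satisfies $\pr\circ\iota=\pr$. In particular, $\dist_0\le\dist_n$ on $A$.

\begin{lem}\label{lem:blaschke}
Let $A$ be a component of $K_n$, let $z\in A$, and let $w\in f^n(A)$. There is $b\in A$ with $f^n(b)=w$ and
\[
\dist_n(z,b)\le\dist_0(f^n(z),w)+n\log d .
\]
\end{lem}

\begin{proof}
Identify $V_n(A)$ and $V_0(f^n(A))$ with $\D$ so that $w=0$. Then $f^n$ is a Blaschke product of degree $k\le d^n$ whose zeros lie in $A$. Let $\rho$ be the distance from $z$ to the nearest zero, and let $\rho'=\dist_0(f^n(z),0)$. We may assume $\rho>0$. Estimating each factor of the product gives $\tanh(\rho'/2)\ge\tanh^k(\rho/2)$. Write $\tanh(\rho/2)=e^{-2x}$. Then
\[
e^{\rho'}\ge\coth kx\ge \tfrac1k\coth x=\tfrac1k e^{\rho}.\qedhere
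\]
\end{proof}

\subsection{The foliation dual to the spine}
An \emph{arc} in $X_n$ is a proper continuous map $(0,1)\to X_n$, not necessarily injective. Each of its ends accumulates on one component of $K_n$. Arcs are oriented, and homotopies of arcs are proper. An arc is \emph{peripheral} if it is homotopic into a funnel.

In the universal cover of $X$, the funnels lift to half-planes with disjoint closures. A lift of an arc starts in one of them and ends in one of them. This pair, taken up to deck transformations, determines the homotopy class. The arc is peripheral exactly when the two half-planes coincide.

The \emph{spine} of $X$ is the set of points of the convex core that are joined to $\Gamma$ by at least two shortest paths; see \cite{Ush99,Mon08}. It is a finite geodesic graph and a deformation retract of $X$, and its vertices have valence at least three. So it has at most $3m-6$ edges.

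From an interior point of an edge there are exactly two shortest paths to $\Gamma$. Extend them to geodesic rays running out the funnels, and call the union of the two rays a \emph{leaf}. A leaf is a non-peripheral arc that meets $\Gamma$ twice, orthogonally.

The leaves through an edge $e$ fill an open strip $R_e$. These strips are disjoint and cover $\Gamma$ up to finitely many points. Reflection in $e$ exchanges the two halves of $R_e$. So arclength along either of the two segments of $R_e\cap\Gamma$ defines the same parameter on the leaves,
\[
s\colon R_e\longrightarrow(0,w_e),\qquad\text{with}\quad\sum_e w_e=L/2 .
\]
The \emph{measure} of a set of leaves is taken with respect to $ds$.

\begin{lem}\label{lem:spine}
The foliation has the following properties.
\begin{enumerate}
\item\label{sp:grad} On each half of $R_e$ we have $|\nabla s(z)|=1/\cosh\dist_X(z,\Gamma)$.
\item\label{sp:width} The leaves of $R_e$ with $s$ in an interval $I$ form a family of extremal width at least $|I|/2\pi$.
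\item\label{sp:thick} The leaves whose segment in the convex core is longer than $2$ have measure $O(1)$.
\item\label{sp:wide} There is an absolute constant $w_*$ with the following property. If a family of lifted arcs joins two distinct half-planes $H,H'$ and has width greater than $w_*$, then these arcs project to the homotopy class of a leaf.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r$ be the signed distance to $\Gamma$. On each half of $R_e$ the metric is
\[
dr^2+\cosh^2r\,ds^2=\cosh^2r\,(dy^2+ds^2),\qquad dy=dr/\cosh r .
\]
This gives \eqref{sp:grad}. In the conformal coordinates $s+iy$, a leaf consists of two vertical segments, each of length less than $\pi$. So \eqref{sp:width} follows from the Cauchy--Schwarz inequality. A set of measure $\mu$ of leaves as in \eqref{sp:thick} sweeps out area at least $2\mu\sinh1$ in the convex core, whose area is $2\pi(m-2)$. This gives \eqref{sp:thick}.

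In \eqref{sp:wide}, the width is at most that of all curves joining the ideal boundaries of $H$ and $H'$. The latter is a decreasing function of $\rho=\dist(H,H')$, so $\rho$ is small when $w_*$ is large. Let $z$ be the midpoint of the common perpendicular. For small $\rho$, a half-plane within distance $\rho/2$ of $z$ has visual angle greater than $2\pi/3$ at $z$. Hence $H$ and $H'$ are the only such half-planes. So $z$ projects to an interior point of an edge, and the lifted leaf through $z$ joins $H$ to $H'$.
\end{proof}

\section{The pull-off principle}\label{sec:pull}

In this section we show that nearly all leaves are cut after a bounded number of pullbacks. Fix
\[
N=6q,\qquad E=K_N\setminus K .
\]
The set $E$ is a compact subset of $X$ with at most $d^Nm$ components. Call a leaf \emph{free} if it is disjoint from $E$.

\begin{theorem}[Pull-off principle]\label{thm:pull}
The free leaves have measure $O(1)$.
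\end{theorem}

We first exclude periodic arcs. Since components of $K$ are components of $K_k$, an arc of $X_k$ with both ends on $K$ is an arc of $X$, and a homotopy of such an arc in $X_k$ is a homotopy in $X$.

\begin{lem}\label{lem:levy}
Let $k\ge1$, and let $\alpha$ be an arc of $X_k$ with both ends on $K$. If $f^k\circ\alpha$ is homotopic to $\alpha$ in $X$, then $\alpha$ is peripheral in $X$.
\end{lem}

\begin{proof}
Choose an arc $\beta_0$ homotopic to $\alpha$ in $X$ that extends continuously to $[0,1]$. If $\beta_j$ is homotopic to $\alpha$ in $X$, then it is homotopic to $f^k\circ\alpha$. Lifting this homotopy gives a lift $\beta_{j+1}$ of $\beta_j$ under $f^k$ that is again homotopic to $\alpha$ in $X$.

The closure of $\beta_0$ avoids $P_f$, so $\beta_0$ is a finite union of subpaths lying in disks as in \ref{H1}. Hence the spherical diameter of $\beta_j$ tends to $0$. All the $\beta_j$ start on the same component $A$ of $K$, and $D_0(A)$ is a neighborhood of $A$. So $\beta_j\subset F_0(A)$ for large $j$.
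\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pull}]
Fix a strip $R_e$ and a component $B$ of $E$. Two leaves of $R_e$ separate the substrip between them from the rest of $X$. If both miss $B$ and some leaf between them meets $B$, then $B$ lies in this substrip. So the leaves of $R_e$ that miss $B$ form an interval or the complement of an interval. It follows that the free leaves form $O(1)$ intervals in total. It suffices to show that each such interval $I$ has length at most $2\pi d^Nw_*$.

Suppose that $I$ is longer. Let $R\subset X_N$ be the corresponding open substrip, and let $\lambda$ be a leaf in $R$. For $0\le k\le N$, the images of the leaves of $R$ under $f^k$ are mutually homotopic arcs of $X$. They are non-peripheral. Indeed, a homotopy of $f^k\circ\lambda$ into a funnel would lift to a homotopy moving $\lambda$ arbitrarily close to a component of $K$.

Lift $f^k|_R$ to a holomorphic map from $R$ to the universal cover of $X$. The lift is at most $d^k$-to-one, so pulling back a conformal metric multiplies its area by at most $d^k$. By Lemma~\ref{lem:spine}\eqref{sp:width}, the images of the leaves have width at least $|I|/(2\pi d^k)>w_*$. By Lemma~\ref{lem:spine}\eqref{sp:wide}, the arc $f^k\circ\lambda$ is homotopic to a leaf.

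There are at most $6m-12<N$ homotopy classes of oriented leaves. Hence $f^i\circ\lambda$ and $f^j\circ\lambda$ are homotopic for some $0\le i<j\le N$. The non-peripheral arc $f^i\circ\lambda$ lies in $X_{N-i}\subset X_{j-i}$ and has both ends on $K$. This contradicts Lemma~\ref{lem:levy}.
\end{proof}

\section{Localization and calibration}\label{sec:loc}

In this section we draw two consequences from the pull-off principle. The first produces a long component of $K$. The second says that pulling back expands long distances.

\begin{theorem}[Localization]\label{thm:loc}
There is a universal constant $c_0>0$ such that some component $A$ of $K$ satisfies $\diam_0A\ge c_0L-O(1)$.
\end{theorem}

\begin{theorem}[Expansion]\label{thm:exp}
For every $\tau>0$ there are $\delta>0$ and $L_\tau$, depending only on $\tau,d,q$, with the following property. Suppose that $L\ge L_\tau$, and that $x,y$ lie in the same component of $K$. If $\dist_0(x,y)\ge\tau L$, then
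\[
\dist_N(x,y)\ge\dist_0(x,y)+\delta L .
\]
\end{theorem}

\subsection{Localization}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
By Theorem~\ref{thm:pull}, the leaves that meet $E$ have measure $L/2-O(1)$. There are $O(1)$ strips and $O(1)$ components of $E$. So for some strip $R_e$, some component $B$ of $E$ and a universal $c>0$, the set $s(B\cap R_e)$ has measure at least $2cL-O(1)$.

Extend the function $\min(s,w_e-s)$ from $R_e$ to $X$ by zero. By Lemma~\ref{lem:spine}\eqref{sp:grad} it is $1$-Lipschitz. Its values on $B$ form a set of measure at least $cL-O(1)$, and therefore $\diam_XB\ge cL-O(1)$. The holomorphic map $\pr$ sends $V_N(B)$ into $X_N\cup B\subset X$. By the Schwarz lemma,
\[
\diam_NB\ge cL-O(1).
\]
Put $A=f^N(B)$ and fix $w\in A$. By Lemma~\ref{lem:blaschke}, $B$ is covered by at most $d^N$ closed balls of radius $\diam_0A+N\log d$, centered at the preimages of $w$. Since $B$ is connected,
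\[
\diam_NB\le2d^N(\diam_0A+N\log d).\qedhere
\]
\end{proof}

\subsection{Calibration}
A leaf could be cut by $E$ very deep inside a funnel. The next lemma shows that this is rare, because it forces $\Gamma_N$ to be long.

\begin{lem}[Calibration]\label{lem:cal}
For every $r>0$, the set $\{x\in\Gamma:\dist_X(x,E)>r+2\}$ has length at most
\[
\frac{2d^NL}{\cosh r}+O(1).
\]
\end{lem}

\begin{proof}
Discard the free leaves, and the leaves whose segment in the convex core is longer than $2$. By Theorem~\ref{thm:pull} and Lemma~\ref{lem:spine}\eqref{sp:thick}, this removes length $O(1)$ from $\Gamma$.

Let $\lambda$ be a remaining leaf through a point $x$ of our set, and choose $y\in\lambda\cap E$. Since $\dist_X(x,y)>r+2$, the point $y$ lies in a funnel $F_0(A)$, at distance greater than $r$ from $\Gamma$. The ray of $\lambda$ beyond $y$ runs from $K_N\setminus A$ to $A$. It therefore crosses $\gamma_N(A)$, at distance greater than $r$ from $\Gamma$.

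The length of $\Gamma_N$ in $X$ is at most $d^NL$. By Lemma~\ref{lem:spine}\eqref{sp:grad}, the leaves that meet $\Gamma_N$ at distance greater than $r$ from $\Gamma$ have measure at most $d^NL/\cosh r$. Each leaf meets $\Gamma$ twice, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exp}]
Choose $r$ with $2d^N/\cosh r\le\tau/8$. By Lemma~\ref{lem:cal}, we can choose $L_\tau$ so that, for $L\ge L_\tau$, the points of $\Gamma$ at distance greater than $r+2$ from $E$ have total length at most $\tau L/4$.

Let $A$ be the component of $K$ containing $x$ and $y$. Put $V=V_0(A)$, $\widetilde E=\pr^{-1}(E)\subset V$ and $t_0=\dist_0(x,y)$. Let $\sigma\colon\R\to V$ be the unit speed geodesic with $\sigma(0)=x$ and $\sigma(t_0)=y$. Let $\xi\colon V\to\R$ be the orthogonal projection to $\sigma$, so that
\begin{equation}\label{eq:proj}
|\nabla\xi(z)|=1/\cosh\dist_0(z,\sigma).
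\end{equation}
We claim that the set
\[
G=\{t\in[0,t_0]:\dist_0(\sigma(t),\widetilde E)\le2r+2\}
\]
has measure $|G|\ge\tau L/2$.

Regard $\gamma=\gamma_0(A)$ as a curve in $V$. For $t\in[0,t_0]$, the geodesic $\xi^{-1}(t)$ meets the connected set $A$, and hence crosses $\gamma$. So $\xi(\gamma)\supset[0,t_0]$. The map $\pr\colon V\setminus A\to X$ is a local isometry for the hyperbolic metric of $V\setminus A$, which dominates that of $V$. Thus lengths along $\gamma$ are no greater in $V$ than in $X$. Lifting paths also gives $\dist_0(z,\widetilde E)\le\dist_X(z,E)$ for $z\in\gamma$.

It follows that the points of $\gamma$ at distance greater than $r+2$ from $\widetilde E$ project under $\xi$ to a set of measure at most $\tau L/4$. By \eqref{eq:proj}, the points of $\gamma$ at distance greater than $r$ from $\sigma$ project to a set of measure at most $L/\cosh r\le\tau L/4$. Every other $t\in[0,t_0]$ lies in $G$. Since $t_0\ge\tau L$, the claim follows.

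Now consider $\iota\colon V_N(A)\to V$. It omits $\widetilde E$, because $\pr\circ\iota$ takes values in $X_N\cup A$. The function $\xi\circ\iota$ is $1$-Lipschitz. We show that there is $\kappa=\kappa(r)<1$ with
\[
|\nabla(\xi\circ\iota)(\zeta)|\le\kappa\qquad\text{whenever }\xi(\iota(\zeta))\in G .
\]
If $\dist_0(\iota(\zeta),\sigma)\ge1$, this follows from \eqref{eq:proj}. Otherwise $\iota(\zeta)$ is within distance $2r+3$ of a point $v\in\widetilde E$. On the ball of that radius around $v$, the hyperbolic metric of $V\setminus\{v\}$ exceeds that of $V$ by a factor greater than one that depends only on $r$. The bound then follows from the Schwarz lemma for $\iota\colon V_N(A)\to V\setminus\{v\}$.

Along any path from $x$ to $y$ in $V_N(A)$, the function $\xi\circ\iota$ takes all values in $[0,t_0]$. So the length of the path is at least
\[
(t_0-|G|)+\frac{|G|}{\kappa}\ \ge\ t_0+\Big(\frac1\kappa-1\Big)\frac{\tau L}{2}.\qedhere
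\]
\end{proof}

\section{Bounds on arc degeneration}\label{sec:arc}

In this section we prove the first half of Theorem~\ref{thm:C}.

\begin{theorem}\label{thm:arc}
We have $L=O(1)$.
\end{theorem}

Choose one point in each postcritical Fatou component so that the resulting set $Z$ is forward invariant. To do this, take the attracting periodic points in the periodic components, and take successive preimages in the others. Then $Z$ has at most $q$ points and meets every component of $K$. Define a continuous function $h\colon K\to[0,\infty)$ by
\[
h(z)=\dist_0(z,Z\cap A),
\]
where $A$ is the component of $K$ containing $z$. Call a number $t>0$ a \emph{barrier} if, for all $z\in K$,
\[
h(z)=t\quad\Longrightarrow\quad h(f^N(z))>t .
\]

\subsection{Existence of barriers}

\begin{lem}\label{lem:barrier}
For every $\epsilon>0$, if $L$ is sufficiently large in terms of $\epsilon,d,q$, then there is a barrier $t\le\epsilon L$.
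\end{lem}

\begin{proof}
Suppose that this fails along a sequence of admissible maps with $L\to\infty$. We suppress the index. Consider the ratios
\[
\dist_0(a,b)/L,\qquad a\in Z,\quad b\in f^{-N}(Z),
\]
where $a$ and $b$ lie in the same component of $K$. There are at most $q^2d^N$ of them. After passing to a subsequence, we may assume that their number is constant and that, listed in increasing order, they converge in $[0,\infty]$. Choose $\tau\in(0,\epsilon]$ so that $3\tau$ is less than every non-zero limit, and put $t=\tau L$.

Since $t$ is not a barrier, there is a point $z$ in some component $A$ of $K$ with $h(z)=t$ and $h(f^N(z))\le t$. Choose $a\in Z\cap A$ with $\dist_0(z,a)=t$. By Lemma~\ref{lem:blaschke}, there is $b\in A\cap f^{-N}(Z)$ with
\begin{equation}\label{eq:near}
\dist_0(z,b)\le\dist_N(z,b)\le t+N\log d .
\end{equation}
Then $\dist_0(a,b)\le2\tau L+O(1)$. By the choice of $\tau$, this forces $\dist_0(a,b)=o(L)$. Hence $\dist_0(z,b)\ge t-o(L)$. Theorem~\ref{thm:exp}, applied with $\tau/2$, now gives
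\[
\dist_N(z,b)\ge t+\delta L-o(L)
\]
with $\delta>0$ fixed along the sequence. This contradicts \eqref{eq:near}.
\end{proof}

\subsection{Trapping}
The next lemma is where we use that $K$ is generated by attracting basins.

\begin{lem}\label{lem:trap}
If $t$ is a barrier, then $h\le t$ on $K$.
\end{lem}

\begin{proof}
The intermediate value theorem gives the following.
\begin{enumerate}[label=$(\ast)$]
\item If $C\subset K$ is connected and meets $Z$, and if $h\le t$ on $f^N(C)$, then $h<t$ on $C$.
\end{enumerate}
Let
\[
Y=\{z\in K:h(f^n(z))\le t\ \text{ for all }n\ge0\},
\]
and let $K'$ be the union of the components of $Y$ that meet $Z$. Both sets are compact and forward invariant. By the minimality of $K$, it suffices to show that $K'$ contains $O_f$ and is stable.

Let $C$ be a path in a postcritical Fatou component, starting at the point of $Z$. Each $f^n(C)$ is a connected subset of $K$ that meets $Z$. These sets converge to an attracting cycle, so $h\le t$ on $f^n(C)$ for all large $n$. By $(\ast)$ and descending induction, the same holds for all $n\ge0$. Thus $C\subset K'$. Since $K'$ is closed, $O_f\subset K'$.

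Next, let $C$ be a connected set that meets $K'$, with $f(C)\subset K'$. After adding to $C$ a component of $K'$ that it meets, we may assume that $C$ meets $Z$. Since $K$ is stable, $C\subset K$. Since $f^N(C)\subset K'$, property $(\ast)$ gives $h<t$ on $C$. Together with $f(C)\subset Y$, this shows that $C\subset Y$, and hence $C\subset K'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
Let $c_0$ be as in Theorem~\ref{thm:loc}, and put $\epsilon=c_0/4q$. Suppose that $L$ exceeds the threshold of Lemma~\ref{lem:barrier}. By Lemma~\ref{lem:trap}, each component $A$ of $K$ is covered by at most $q$ closed balls of radius $\epsilon L$ in $V_0(A)$. Since $A$ is connected, $\diam_0A\le2q\epsilon L=c_0L/2$. Theorem~\ref{thm:loc} gives $c_0L-O(1)\le c_0L/2$, so $L=O(1)$.
\end{proof}

\section{Bounds on loop degeneration}\label{sec:loop}

In this section we complete the proof of Theorem~\ref{thm:C}.

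\begin{theorem}\label{thm:loop}
The lengths of the closed geodesics of $X$ are bounded below by a positive universal constant.
\end{theorem}

\subsection{Cutting annuli}
An annulus of finite modulus is conformally a flat cylinder of circumference one. We refer to the horizontal curves of this cylinder as its \emph{circles}.

\begin{lem}\label{lem:cut}
Let $\mathcal A\subset\wC$ be an annulus of finite modulus. Suppose that no circle of $\mathcal A$ meeting a component $B$ of $K_1$ is contained in $D_1(B)$. Then the circles that miss $K_1$ fill at most $dm+1$ disjoint annuli, of total modulus at least $\Mod\mathcal A-dL$.
\end{lem}

\begin{proof}
The heights of the circles that meet a component $B$ form an interval, since $B$ is connected. Each of these circles crosses the funnel $F_1(B)$. By \eqref{eq:funnel}, the interval has length at most $2\ell_1(B)/\pi$. There are at most $dm$ components, and the sum of these bounds is $2dL/\pi\le dL$.
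\end{proof}

\subsection{The Thurston matrix}
Let $\mathcal S$ be the set of primitive closed geodesics of $X$ of length less than $1$, including any such components of $\Gamma$. By the collar lemma \cite[Chapter 4]{Bus92}, they are simple and disjoint, so there are at most $2m-3$ of them. Moreover, each $\gamma\in\mathcal S$ has an embedded collar $\mathcal A_\gamma\subset X$ with
\[
\Mod\mathcal A_\gamma\ge\frac{\pi}{\ell(\gamma)}-1 ,
\]
where $\ell$ denotes length in $X$. For $\gamma,\beta\in\mathcal S$ put
\[
T_{\gamma\beta}=\sum_{\beta'}\frac1{\deg(f\colon\beta'\to\beta)} ,
\]
the sum being over the components $\beta'$ of $f^{-1}(\beta)$ that are homotopic to $\gamma$ in $X$.

\begin{lem}\label{lem:spec}
The spectral radius of $T$ is less than $1$.
\end{lem}

\begin{proof}
Consider the components of $f^{-n}(\mathcal A_\beta)$ that are homotopic to $\gamma$ in $X$. They are disjoint annuli in $X_n$. Lifting homotopies shows that their total modulus is at least $(T^n)_{\gamma\beta}\Mod\mathcal A_\beta$.

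A simple closed curve homotopic to $\gamma$ has a component of $K$ on each side, and these components have interior. So its spherical length is at least some $c(f)>0$. The length--area inequality gives
\[
(T^n)_{\gamma\beta}\Mod\mathcal A_\beta\le\area(X_n)/c(f)^2 ,
\]
with area taken in the spherical metric. The sets $X_n$ decrease to a subset of $J_f$, so the right side tends to $0$ by \ref{H2}. Hence $T^n\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Let $\gamma\in\mathcal S$. The circles of $\mathcal A_\gamma$ miss $K$ and are non-trivial in $X$. If $B$ is a component of $K_1\setminus K$, then $D_1(B)$ is a disk in $X$ and contains none of them. So Lemma~\ref{lem:cut} applies. By Theorem~\ref{thm:arc}, it gives $O(1)$ disjoint annuli in $X_1$, homotopic to $\gamma$ in $X$, of total modulus at least $\pi/\ell(\gamma)-O(1)$.

Each of these annuli is homotopic in $X_1$ to a simple closed geodesic $\beta'$ of $X_1$, of length $\ell'(\beta')$. Those belonging to the same $\beta'$ lift disjointly to its annular cover, so their total modulus is at most $\pi/\ell'(\beta')$. The geodesics with $\ell'(\beta')\ge1$ therefore contribute $O(1)$. If $\ell'(\beta')<1$, then $\beta'$ is a component of $f^{-1}(\beta)$ for some $\beta\in\mathcal S$, and $\ell'(\beta')=\deg(f\colon\beta'\to\beta)\,\ell(\beta)$. Thus the vector $v_\gamma=1/\ell(\gamma)$ satisfies
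\[
v\le Tv+C\mathbf 1
\]
coordinatewise, with $C$ universal.

By Lemma~\ref{lem:spec}, $(I-T)^{-1}=\sum_{n\ge0}T^n$ has non-negative entries. So $v\le C(I-T)^{-1}\mathbf 1$. The matrix $T$ has size at most $2q-3$, and each entry is a sum of at most $d$ reciprocals of positive integers not exceeding $d$. Only finitely many such matrices exist, and hence $v=O(1)$.
\end{proof}

Theorems~\ref{thm:arc} and~\ref{thm:loop} together prove Theorem~\ref{thm:C}.

\section{Compactness and polynomial-like restrictions}\label{sec:compact}

In this section we deduce Theorems~\ref{thm:A} and~\ref{thm:B}. Call an admissible map \emph{normalized} if $0$, $1$ and $\infty$ lie in three different components of $K$. Since $m\ge3$, every admissible map is conjugate to a normalized one.

\subsection{Proof of Theorem~\ref{thm:A}}

\begin{prop}[Precompactness]\label{prop:compact}
If $f$ is normalized, then the spherical diameters of the components of $K_1$, and the spherical distances between them, are bounded below by a universal constant $c>0$. The normalized admissible maps of degree $d$ with $q(f)\le q$ form a precompact subset of $\Rat_d$.
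\end{prop}

\begin{proof}
All distances in this proof are spherical. Fix $r_0>0$ so that a disk of radius $r_0$ contains at most one of $0,1,\infty$. Let $B$ be a component of $K_1$ with $\diam B<r_0$, let $b\in B$, and put
\[
\mathcal A=\{z:\diam B<\dist(z,b)<r_0\}.
\]
Each circle of $\mathcal A$ has $B$ on one side and two of the points $0,1,\infty$ on the other. If it met a component $B'$ of $K_1$ and lay in $D_1(B')$, then one of its sides would lie in $D_1(B')$. This is impossible, because $B'\ne B$ and $D_1(B')\cap K_1=B'$. So Lemma~\ref{lem:cut} applies.

The resulting annuli are non-trivial in $X_1$. Since $X_1$ covers $X$, Theorem~\ref{thm:loop} shows that each has modulus $O(1)$. Hence $\Mod\mathcal A=O(1)$, which bounds $\diam B$ from below.

By \eqref{eq:funnel} and Theorem~\ref{thm:arc}, any two components of $K_1$ are separated by an annulus of definite modulus. Two continua of definite diameter that are separated by such an annulus are a definite distance apart. This proves the first assertion.

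A disk of diameter less than $c$ meets at most one component of $K_1$. Its image under $f$ therefore omits at least two components of $K$. In particular, it omits three points at mutual distances at least $c$. By Montel's theorem, our maps form a normal family on $\wC$. A uniform limit on $\wC$ of rational maps of degree $d$ is a rational map of degree $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The maps in $\HH$ are admissible. For carpets this was checked in \S\ref{sec:core}, and in general it is Theorem~\ref{thm:cut}. By \ref{H3}, $q(f)$ is constant on $\HH$. So $\HH$ lies in the image of a compact subset of $\Rat_d$, by Proposition~\ref{prop:compact}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

\begin{lem}\label{lem:pl}
Let $A$ be a periodic component of $K$, of period $p$. Then $f^p\colon D_p(A)\to D_0(A)$ is polynomial-like with filled Julia set $A$, and
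\[
\Mod\big(D_0(A)\setminus\overline{D_p(A)}\big)\ge\varepsilon
\]
for a universal $\varepsilon>0$.
\end{lem}

\begin{proof}
The map is proper. Its degree $k$ is at least $2$, because the cycle of $A$ contains the immediate basin of an attracting cycle, and hence a critical point. Write $\ell_n=\ell_n(A)$, so that $\ell_p=k\ell_0$.

The annulus $V_n(A)\setminus A$ is a flat cylinder of circumference $\ell_n$ and height $\pi$. Let $u_n$ be the height above the end at $A$, divided by $\pi$. Then $u_n$ is harmonic with flux $\ell_n/\pi$, and $F_n(A)=\{u_n<1/2\}$.

On $V_p(A)\setminus A$, the bounded harmonic function $v=u_p-u_0\circ\iota$ is non-negative by the maximum principle. The function $u_0\circ\iota$ vanishes at $A$ and has flux $\ell_0/\pi$. Its mean on $\gamma_p(A)$ is therefore $1/(2k)$, and the mean of $v$ is at least $1/4$. The curve $\gamma_p(A)$ has hyperbolic length at most $d^qL=O(1)$. By Harnack's inequality, $v\ge\eta$ on this curve, for a universal $\eta>0$.

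Thus $u_0\circ\iota\le1/2-\eta$ on $\gamma_p(A)$, and hence on $F_p(A)$. So $\overline{D_p(A)}$ lies in $D_0(A)$ and avoids the annulus $\{1/2-\eta<u_0<1/2\}$. This annulus has modulus $\pi\eta/\ell_0\ge\pi\eta/L$.

Finally, $A$ is a full continuum that is completely invariant under this polynomial-like map. So it is the filled Julia set.
\end{proof}

We use the following compactness theorem \cite[Theorem 5.8]{McM94}. Consider the polynomial-like maps of a fixed degree with connected Julia set and modulus at least $\varepsilon$, normalized so that the filled Julia set contains $0$ and has Euclidean diameter $1$. Every sequence of them has a subsequence converging, in the Carath\'eodory topology, to a polynomial-like map of the same degree with connected Julia set and modulus at least $\varepsilon$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Proposition~\ref{prop:compact}, we may choose the representative $f$ to be a limit of normalized maps $f_j$ with $[f_j]\in\HH$. Pass to a subsequence along which the action of $f_j$ on the components of $K_{f_j}$, with its degrees, is constant, and each component converges in the Hausdorff metric. The limits are disjoint continua. Their union $K^\infty$ is forward invariant under $f$ and contains the critical values of $f$.

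Let $A_j\to A^\infty$ be periodic components, of period $p$. Use a coordinate in which $\infty$ lies in the limit of another component. By Proposition~\ref{prop:compact}, the sets $A_j$ stay in a bounded region and have diameters bounded below. By Lemma~\ref{lem:pl} and the compactness theorem, a subsequence of the maps $f_j^p\colon D_p(A_j)\to D_0(A_j)$ converges to a polynomial-like restriction $f^p\colon U\to V$. It has the same degree, connected Julia set and modulus at least $\varepsilon$. The ranges obtained from different components are disjoint, since the disks $D_0(A_j)$ are.

By \eqref{eq:funnel}, $D_p(A_j)$ contains a neighborhood of $A_j$ of definite size. Hence $A^\infty\subset U$. Being invariant under $f^p$, the set $A^\infty$ lies in the filled Julia set $\mathcal K$ of the restriction. Every critical orbit of $f$ enters a periodic component of $K^\infty$, and therefore one of the filled Julia sets.

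Attracting, parabolic and Cremer points, and boundaries of Siegel disks, lie in the closure of the postcritical set \cite[\S\S8--11]{Mil06}. So they lie in periodic components of $K^\infty$. A Siegel disk with boundary in the full set $\mathcal K$ either lies in $\mathcal K$ or contains its complement. The second case is impossible, since $f^p$ is not injective on $U\setminus\mathcal K$. This accounts for all non-repelling periodic points.

For carpets, the periodic components of $K_{f_j}$ are the closures of the periodic Fatou components. This gives the last assertion.
\end{proof}

\section{Julia sets without countable cut sets}\label{sec:cut}

In this section we identify the admissible maps topologically.

\begin{theorem}\label{thm:cut}
For a hyperbolic rational map $f$, the following are equivalent.
\begin{enumerate}
\item\label{c1} The Julia set $J=J_f$ has no countable cut set.
\item\label{c2} There is a stable set $K\supset O_f$ with finitely many components, such that all components of all the sets $f^{-n}(K)$ are full.
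\item\label{c3} The map $f$ is admissible.
\end{enumerate}
\end{theorem}

Clearly \eqref{c3} implies \eqref{c2}. For the other implications we need three classical facts \cite{Kur68}.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} A continuum covered by countably many disjoint closed sets lies in one of them (Sierpi\'nski's theorem).
\item\label{T2} If a compact set separates two points of $\wC$, then so does one of its components.
\item\label{T3} If a locally connected continuum separates two points of $\wC$, then so does some Jordan curve contained in it.
\end{enumerate}

\begin{proof}[Proof that \eqref{c2} implies \eqref{c1}]
By stability, any two components of the sets $f^{-n}(K)$, $n\ge0$, are equal or disjoint. These countably many continua cover the Fatou set. By Montel's theorem, their interiors lie in the Fatou set.

Suppose that $Y$ is countable and $J\setminus Y=J_1\sqcup J_2$, where the sets $J_i$ are non-empty and neither meets the closure of the other. Choose $x_i\in J_i$. The compact set $\{z:\dist(z,J_1)=\dist(z,J_2)\}$ misses $J\setminus Y$ and separates $x_1$ from $x_2$. By \ref{T2}, so does one of its components $C$.

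Since $C\cap J$ is countable, \ref{T1} shows that $C$ lies in a single component $A$ of some $f^{-n}(K)$. As $A$ is full, all but one of the complementary components of $C$ lie in $A$. So $x_1$ or $x_2$ lies in $\Int A$, and hence in the Fatou set. This is a contradiction.
\end{proof}

For the rest of the section we assume \eqref{c1}. In particular, $J$ is connected.

\subsection{Tame sets}
A path is \emph{thin} if its image meets $J$ in a countable set. A \emph{piece} is a compact set in which any two points are joined by a thin path. A compact set $S$ is \emph{tame} if
\begin{itemize}
\item it contains every Fatou component that it meets, and
\item for every $\epsilon>0$, it is a finite union of pieces of diameter less than $\epsilon$.
\end{itemize}
A tame set has finitely many components, and each of them is tame.

The set $O_f$ is tame. Indeed, by \ref{H2} we may take as pieces the images of small convex subsets of $\overline\D$ under the Riemann maps. If $S\supset O_f$ is tame, then so is $f^{-1}(S)$. Small pieces away from the critical values lift homeomorphically to small pieces. The rest of $f^{-1}(S)$ lies in a compact subset of the Fatou set, where small round disks serve as pieces.

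\begin{lem}\label{lem:full}
Every tame continuum $S$ is full.
\end{lem}

\begin{proof}
Given a finite cover of $S$ by pieces, any two sufficiently close points of $S$ lie in equal or intersecting pieces. So close points are joined by small thin paths in $S$. Thus $S$ is locally connected, and every loop in $S$ is a uniform limit of thin loops in $S$.

Suppose that $S$ is not full. Then some Jordan curve in $S$ separates two points $x,y\in J\cup(\wC\setminus S)$. This is clear if $S=\wC$, and otherwise follows from \ref{T3}. A nearby thin loop $C\subset S$ is non-trivial in $\wC\setminus\{x,y\}$, so it also separates $x$ from $y$.

By \eqref{c1}, $J\setminus C$ lies in one complementary component of $C$. Hence one of the two points, say $x$, lies in a complementary component $\Omega$ that is contained in a Fatou component $U$. The boundary $\partial\Omega\subset C$ separates the sphere, so it is uncountable. It therefore has a point in $\overline U\setminus J=U$. Then $U$ meets $S$, so $U\subset S$. Thus $x\in S\setminus J$, a contradiction.
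\end{proof}

\begin{lem}\label{lem:conn}
Let $g$ be a non-constant rational map, and let $A\subset A'$ be full continua such that $A'\setminus A$ contains no critical value of $g$. If $B'$ is a component of $g^{-1}(A')$, then $B'\cap g^{-1}(A)$ is connected.
\end{lem}

\begin{proof}
Choose a closed Jordan disk $D'$, with $A'$ in its interior, that contains no further critical values. Take it so small that the component $W$ of $g^{-1}(D')$ containing $B'$ meets $g^{-1}(A')$ only in $B'$. Let $D\subset\Int D'$ be a closed Jordan disk with $A$ in its interior. A deformation retraction of $D'$ onto $D$ lifts under $g$, so $W\cap g^{-1}(D)$ is a continuum. Now intersect over a nested sequence of disks $D$ shrinking to $A$.
\end{proof}

\subsection{Construction of $K_f$}

\begin{proof}[Proof that \eqref{c1} implies \eqref{c3}]
It suffices to show that $K_f$ is tame. Then all the sets $f^{-n}(K_f)$ are tame, and Lemma~\ref{lem:full} applies to their components.

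Consider the tame forward invariant sets that contain $O_f$ and are contained in $K_f$. The set $O_f$ is one of them. Choose one, $S$, with the least number of components. Let $S_k$ be the union of the components of $f^{-k}(S)$ that meet $S$. Then
\[
S=S_0\subset S_1\subset S_2\subset\cdots,\qquad f(S_{k+1})\subset S_k .
\]
Each $S_k$ is tame and forward invariant, and it lies in $K_f$ because $K_f$ is stable. By the choice of $S$, each component of $S_k$ contains exactly one component of $S$. We will show that $S_\infty=\overline{\bigcup_kS_k}$ is tame and stable, so that $K_f=S_\infty$.

\smallskip\noindent\emph{Step 1: for every $k\ge 0$,}
\begin{equation}\label{eq:level}
S_{k+1}\cap f^{-k}(S)=S_k .
\end{equation}
Let $B'$ be a component of $S_{k+1}$. It is a component of $f^{-k}(A')$ for some component $A'$ of $S_1$. The set $A=A'\cap S$ is a component of $S$ and contains $A'\cap P_f$. By Lemmas~\ref{lem:full} and~\ref{lem:conn}, $B'\cap f^{-k}(S)=B'\cap f^{-k}(A)$ is connected. It meets $S$, so it lies in $S_k$. The reverse inclusion is clear.

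\smallskip\noindent\emph{Step 2: $S_{k+1}$ is the union of $S_k$ and finitely many pieces that meet $S_k$ and have diameter at most $C\theta^k$.} Here $C$ does not depend on $k$.

Since $P_f\subset\Int S$, we can cover $S_1$ by finitely many pieces so small that each piece not contained in $S$ lies in a closed round disk disjoint from $P_f$. Call these the \emph{outer} pieces, and let $\nu$ be their number.

Let $x\in S_{k+1}\setminus S_k$. By \eqref{eq:level}, $f^k(x)\in S_1\setminus S$. Every component of $S_1$ meets $S$, so there is a chain of at most $\nu$ outer pieces, each meeting the next, from $f^k(x)$ to $S$. Lift this chain by $f^k$, starting at $x$. The union of the lifts is a piece, and by \ref{H1} its diameter is at most $C\theta^k$. It is a connected subset of $f^{-k-1}(S)$ containing $x$, so it lies in $S_{k+1}$. It meets $f^{-k}(S)$, so it meets $S_k$ by \eqref{eq:level}. Only finitely many such unions occur. We call them the \emph{links} of level $k$.

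\smallskip\noindent\emph{Step 3: $S_\infty$ is tame.}
A Fatou component that meets $S_\infty$ is open, so it meets some $S_k$ and is contained in it.

Given $\epsilon>0$, fix $k$ with $\sum_{j\ge k}C\theta^j<\epsilon$, and cover $S_k$ by finitely many pieces $Q\subset S_k$ of diameter less than $\epsilon$. Put $Q_k=Q$, and let $Q_{j+1}$ be the union of $Q_j$ with the links of level $j$ that meet it. By Step 2, the finitely many sets $Q_\infty=\overline{\bigcup_jQ_j}$ have union $S_\infty$, and their diameters are less than $3\epsilon$.

Let $x\in Q_\infty$. There are finitely many links of each level, and they are compact. A diagonal argument therefore gives points $x_j\in Q_j$, $j\ge k$, converging to $x$, such that $x_j$ and $x_{j+1}$ are equal or lie in a common link of level $j$ contained in $Q_{j+1}$. Joining consecutive points by thin paths in these links gives a thin path in $Q_\infty$ from $Q$ to $x$. So $Q_\infty$ is a piece.

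\smallskip\noindent\emph{Step 4: $S_\infty$ is stable.}
The set $S_\infty$ is tame, forward invariant and contained in $K_f$. So each of its components $A$ contains exactly one component of $S$. Thus the sets $A_k=A\cap S_k$ are full continua containing $A\cap P_f$, and their union is dense in $A$.

Let $B$ be a component of $f^{-1}(S_\infty)$ that meets $S_\infty$, and put $A=f(B)$. Then $B$ contains a component of $S_\infty$, so it meets $S$. By Lemma~\ref{lem:conn}, $B\cap f^{-1}(A_k)$ is a connected subset of $f^{-k-1}(S)$. It meets $S$, so it lies in $S_{k+1}$. Since $f$ is an open map and $B$ is relatively open in $f^{-1}(A)$, the union of these sets is dense in $B$. Hence $B\subset S_\infty$.
\end{proof}

\begin{rmk}\label{rmk:example}
Condition \eqref{c2} gives examples that are not carpets. Take a carpet component of disjoint type. By \cite[Theorem A]{DL25}, its boundary contains a map for which one cycle has multiplier $-1$ and the other $2d-3$ cycles are attracting. The quadratic-like restrictions of Theorem~\ref{thm:B} persist under perturbation. After a period doubling bifurcation we obtain a hyperbolic map for which one cycle of small filled Julia sets consists of basilicas, and the others of closed disks. Their union is stable and contains all critical points, so the remaining components of its preimages are homeomorphic copies of them. Thus \eqref{c2} holds, and the new hyperbolic component is bounded by Theorem~\ref{thm:A}, although its Fatou components touch.
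\end{rmk}

\end{document}
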